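# Summands of Algebraically Slice Knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Livingston showed that the concordance group of algebraically slice knots contains a subgroup isomorphic to $\mathbb Z_2^\infty$. We show that his subgroup is a direct summand of the concordance group, in both the smooth and the topological category. More generally, every term of the solvable filtration contains a summand $\mathbb Z^\infty\oplus\mathbb Z_2^\infty$ of the concordance group. The group of topologically slice knots has a summand $\mathbb Z_2^\infty$, as conjectured by Hedden, Kim and Livingston. The same method shows that every knot of algebraic order 4 has infinite concordance order, so Levine's homomorphism does not split.

## 1 Introduction

Knots in $S^3$, taken up to concordance, form a countable abelian group $\mathcal C$ [FM]. Levine [Le1, Le2] mapped $\mathcal C$ onto the algebraic concordance group,
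$$\phi\colon\mathcal C\to\mathcal G\cong\mathbb Z^\infty\oplus\mathbb Z_2^\infty\oplus\mathbb Z_4^\infty .$$
The kernel $\mathcal A$ is the group of algebraically slice knots. It is nontrivial by Casson and Gordon [CG], contains $\mathbb Z^\infty$ by Jiang [J], and contains $\mathbb Z_2^\infty$ by Livingston [L1].

Livingston's theorem has been strengthened in two directions. Cochran, Orr and Teichner [COT1] defined the solvable filtration $\mathcal C\supset\mathcal F_0\supset\mathcal F_{0.5}=\mathcal A\supset\mathcal F_1\supset\cdots$, and Cochran, Harvey and Leidy [CHL2] found $\mathbb Z_2^\infty$ in $\mathcal F_n/\mathcal F_{n.5}$ for all $n\ge2$. In the smooth category, Hedden, Kim and Livingston [HKL] found $\mathbb Z_2^\infty$ in the subgroup $\mathcal T$ of topologically slice knots, and conjectured that $\mathcal T$ has a summand of this form.

All of these results produce subgroups. To produce summands one needs homomorphisms, and the invariants involved are obstructions that depend on a choice of metabolizer. Floer theory gives free summands of $\mathcal A$ and $\mathcal T$ in the smooth category [L2, Ho]. We know of no earlier construction of a 2-torsion summand of either group, or of a free summand of $\mathcal A$ in the topological category.

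Much the same gap appears for 4-torsion. Livingston and Naik [LN1, LN2] proved that a knot has infinite order if, for some prime $p\equiv3 \bmod 4$, the $p$-primary homology of its 2-fold branched cover is cyclic of order an odd power of $p$. Such knots do not have order 1 or 2 in $\mathcal G$, and further families are treated in [LN3]. These results point to the conjecture, discussed in [L1], that no element of order 4 in $\mathcal G$ comes from torsion in $\mathcal C$.

In this paper we turn the obstructions into homomorphisms and prove the following. The first and third statements hold in both categories.

1. For each $n\ge1$, the group $\mathcal F_n$ contains a direct summand of $\mathcal C$ isomorphic to $\mathbb Z^\infty\oplus\mathbb Z_2^\infty$. It maps isomorphically onto a summand of $\mathcal F_n/\mathcal F_{n.5}$. For $n=1$ its torsion subgroup is Livingston's (Theorems 3.1 and 4.4).
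2. The subgroup $\mathbb Z_2^\infty\subset\mathcal T$ of [HKL] is a direct summand of $\mathcal T$ and of the smooth concordance group (Theorem 3.2).
3. If $K$ has finite order in $\mathcal C$, then $K\#K$ is algebraically slice (Theorem 5.3).

We do not settle whether $\mathcal C\cong\mathbb Z^\infty\oplus\mathbb Z_2^\infty$, or whether $\mathcal C$ has torsion of order other than 2.

All three results come from a unique factorization theorem for forms equipped with a function. The idea of treating a form and its Casson–Gordon function as one object, up to Witt equivalence, is Gilmer's [Gi]. The shape of our theorem parallels the structure theory in [DNO], and Lemma 2.4 uses differences as in the proof of the Darmois–Skitovich theorem. The knots, and the tower of groups in Section 4, are adapted from [L1] and [CHL1, CHL2]. The use of signatures modulo $\mathbb Z$ in Section 5 comes from [LN1].

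## 2 Algebraic building blocks

A *form* $(H,\lambda)$ will mean one of the following:

- a nonsingular linking form on a finite abelian group;
- a nonsingular hermitian linking form on a finitely generated torsion module over $\Lambda=\mathbb Q[t^{\pm1}]$;
- a nonsingular skew form on a finite dimensional rational vector space, with an isometry $t$.

Submodules are subgroups in the first case and $t$-invariant subspaces in the others. In each case $H$ has finite length and $L\mapsto L^\perp$ is an inclusion reversing involution on submodules. If $L\subset L^\perp$, then $L^\perp/L$ inherits a form. A *metabolizer* is a submodule with $L=L^\perp$.

Fix an abelian group $U$ and an exact additive functor $H\mapsto\tilde H$ from modules to abelian groups. Until Section 5 the functor will be the identity. A *triple* $X=(H,\lambda,f)$ is a form together with a function $f\colon\tilde H\to U$ satisfying $f(0)=0$. In statements about $f$ we write $x\in L$ for $x\in\tilde L$. This is harmless, because the functor preserves inclusions, sums, intersections, images and quotients.

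The sum of two triples is the orthogonal sum with function $f_1(x)+f_2(y)$, and $-X=(H,-\lambda,-f)$. A triple is *metabolic* if $f$ vanishes on some metabolizer. A submodule $L\subset L^\perp$ is *reducing* if $f(x+l)=f(x)$ for all $x\in L^\perp$ and $l\in L$. Then $L^\perp/L$ is a triple, called a *reduction* of $X$. A triple with no nonzero reducing submodule is *reduced*. A reduction of a reduction is a reduction, and a summand of a reduced triple is reduced.

Write $\nabla_xf(y)=f(y+x)-f(y)$. A family of triples is *tame* if it is closed under isomorphisms, sums, negatives, summands and reductions, and every submodule $N$ of a member satisfies:

**(T1)** If $f$ is additive on $N$, then $f$ vanishes on $N$.

**(T2)** If $\nabla_x\nabla_y\nabla_bf=0$ for all $x,y\in H$ and $b\in N$, then $\nabla_bf=0$ for all $b\in N$.

**Lemma 2.1.** *The following families are tame.*

(A) *$H$ is finite and $U=\mathbb Q$.*

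(B) *$H$ is a $\Lambda$-module, $U$ is arbitrary, and $f(2x)=f(x)$ for all $x$.*

(C) *$H$ is a rational vector space with isometry, $p$ is a fixed prime, and $\tilde H$ is the group of bounded sequences $(x_m)$, meaning those contained in a finitely generated $\mathbb Z_{(p)}$-submodule. The group $U$ consists of real sequences modulo those that are eventually zero. The function has the form $f((x_m))=(F_m(x_m))$, where each $F_m\colon H\to\mathbb R$ is invariant under translation by some lattice spanning $H$.*

*Proof.* The closure properties are clear; for reductions in (C), compose $F_m$ with a linear section of $L^\perp\to L^\perp/L$.

Under the hypothesis of (T2), the expression $\delta(x,b)=f(x+b)-f(x)-f(b)$ is additive in $x\in H$ and in $b\in N$. If $\delta=0$, then (T1) gives the conclusion of (T2). So it suffices to prove (T1) and to show that $\delta=0$.

In (A), every homomorphism from a finite group to $\mathbb Q$ is zero, which gives both.

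In (B), (T1) follows from $f(x)=f(2x)=2f(x)$. Also $\delta(x,b)=\delta(2x,2b)=4\delta(x,b)$. Thus $\delta(3x,b)=0$ for all $x$, and $\delta=0$.

In (C), it suffices to show that an additive function $g$ given by periodic functions $G_m$ is zero, since this applies to $f|_N$ and to $\delta(\cdot,b)$. Fix a bounded sequence $(b_m)$. For all large $m$ we have $G_m((k+1)b_m)=G_m(kb_m)+G_m(b_m)$ for every integer $k$. Otherwise, choosing a bad $k_m$ for infinitely many $m$ would contradict additivity for the bounded sequences $(k_mb_m)$ and $(b_m)$. Since $G_m(kb_m)$ is periodic in $k$, it follows that $G_m(b_m)=0$ for large $m$. ∎

For the rest of this section, all triples belong to one tame family.

**Lemma 2.2.** *Let $X_1,X_2$ be reduced, and let $L$ be a reducing submodule of $X_1\oplus X_2$. Then there are splittings of triples $X_i=A_i\oplus B_i$ with $A_1\cong-A_2$ and $L^\perp/L\cong B_1\oplus B_2$.*

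*Proof.* Let $A_i$ be the projection of $L$ to $H_i$. If $a\in A_1^\perp$ and $(x,y)\in L$, then $(a,0)\in L^\perp$, so $f_1(a+x)+f_2(y)=f_1(a)$. Taking $a=0$ gives $f_1(x)+f_2(y)=0$. Hence
$$f_1(a+x)=f_1(a)+f_1(x)\qquad(a\in A_1^\perp,\ x\in A_1).$$

In particular $f_1$ is additive on $N=A_1\cap A_1^\perp$, and so vanishes there. The displayed identity then shows that $f_1$ is $N$-invariant on $A_1+A_1^\perp=N^\perp$. Thus $N$ is reducing, so $N=0$, and $X_1=A_1\oplus A_1^\perp$ as triples. The same holds for $X_2$. Put $B_i=A_i^\perp$.

Since $L$ is isotropic, $L\cap H_i\subset A_i\cap A_i^\perp=0$. So $L$ is the graph of an isomorphism $A_1\to A_2$, and this isomorphism negates both $\lambda$ and $f$. Finally, $L^\perp=L\oplus B_1\oplus B_2$. ∎

**Lemma 2.3.** *Each triple $X$ has a reduced reduction $r(X)$, unique up to isomorphism. The triple $X$ is metabolic if and only if $r(X)=0$.*

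*Proof.* A maximal reducing submodule gives existence. Suppose $X_i=L_i^\perp/L_i$ is reduced for $i=1,2$. Let $L$ be the diagonal image of $L_1^\perp\cap L_2^\perp$ in $X_1\oplus-X_2$. It is isotropic, and the function vanishes on it.

If $([y],[z])\in L^\perp$, then $y-z\in(L_1^\perp\cap L_2^\perp)^\perp=L_1+L_2$. After changing representatives we have $y=z$, so $([y],[z])\in L$. Thus $L$ is a reducing metabolizer, and Lemma 2.2 gives $X_1\cong X_2$.

The last assertion holds because a metabolizer is reducing exactly when $f$ vanishes on it. ∎

Let $Z(X)$ be the largest submodule under whose translations $f$ is invariant. Call $X$ *aperiodic* if $Z(X)=0$.

**Lemma 2.4.** *We have $Z(X_1\oplus X_2)=Z(X_1)\oplus Z(X_2)$. A reduced triple splits as $X=Z(X)\oplus X'$, where $f=0$ on $Z(X)$ and $X'$ is aperiodic. An aperiodic triple has a unique splitting into indecomposable triples.*

*Proof.* If $(x,y)\in Z(X_1\oplus X_2)$, then as above $f_1(a+x)=f_1(a)+f_1(x)$ for all $a\in H_1$. By (T1), $f_1$ vanishes on the projection of $Z(X_1\oplus X_2)$, so this projection lies in $Z(X_1)$. The first assertion follows. For the second, $Z(X)\cap Z(X)^\perp$ is reducing and hence zero, and we take $X'=Z(X)^\perp$.

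Now let $X=A\oplus B=C\oplus D$ be two splittings of an aperiodic triple. Denote components by subscripts. We have $\nabla_a\nabla_yf=0$ for $a\in A$ and $y\in B$, and therefore
$$\nabla_y\nabla_hf=\nabla_y\nabla_{h_B}f\qquad(y\in B,\ h\in H).$$
The same holds for $A$, $C$ and $D$. Difference operators commute, so these identities persist when further differences are applied.

Take $a\in A$, write $a=c+d$ with $c\in C$ and $d\in D$, and set $b=c_B=(-d)_B$. For $y,z\in B$,
$$\nabla_y\nabla_z\nabla_bf=\nabla_y\nabla_z\nabla_cf=\nabla_y\nabla_{z_C}\nabla_cf=\nabla_y\nabla_{z_C}\nabla_{-d}f=0 .$$
The first and third equalities use $y\in B$, and the second uses $c\in C$. The last holds because $z_C\in C$ and $-d\in D$. Since $b\in B$, the vanishing extends to all $y,z\in H$.

The elements $b$ obtained in this way form a submodule. By (T2) it lies in $Z(X)=0$. So projection onto $C$ preserves $A$, and by symmetry it preserves $B$. Hence
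$$X=(A\cap C)\oplus(A\cap D)\oplus(B\cap C)\oplus(B\cap D).$$
Thus two indecomposable summands either coincide or are orthogonal, which gives uniqueness. ∎

Let $\mathcal W$ be the abelian group generated by the isomorphism classes of nonzero, reduced, aperiodic, indecomposable triples $Y$, with relations $[Y]+[-Y]=0$. It is a direct sum of copies of $\mathbb Z$ and $\mathbb Z_2$, the latter corresponding to those $Y$ with $Y\cong-Y$. Given $X$, write $r(X)=Z\oplus X'$ as in Lemma 2.4. Define $w(X)\in\mathcal W$ to be the sum of the classes of the indecomposable summands of $X'$.

**Theorem 2.5.**

(a) *$w(X_1\oplus X_2)=w(X_1)+w(X_2)$, and $w$ vanishes on metabolic triples.*

(b) *If $w(X)$ has finite order, then $X'\cong-X'$.*

(c) *If $w(X)=0$ and $(H,\lambda)$ has a metabolizer, then $X$ is metabolic.*

*Proof.* By Lemma 2.4, $w$ is additive on splittings of a reduced triple. Clearly $w(-X)=-w(X)$. By Lemmas 2.2 and 2.3, we can write $r(X_i)=A_i\oplus B_i$ with $A_1\cong-A_2$ and $r(X_1\oplus X_2)\cong B_1\oplus B_2$. This gives (a).

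Two distinct indecomposable summands of $X'$ cannot be isomorphic to each other's negatives, since the graph of such an isomorphism would be reducing. So no cancellation occurs in the sum defining $w(X)$. This proves (b), and shows that $w(X)=0$ forces $X'=0$.

In the situation of (c), $r(X)=Z$ therefore has zero function and no nonzero isotropic submodule. So $Z$ is also the reduced reduction of $(H,\lambda,0)$. That triple is metabolic, and Lemma 2.3 gives $Z=0$. ∎

Say that a homomorphism $h\colon G\to\mathcal W$ *splits* a subgroup $S$ if it maps $S$ isomorphically onto a summand of $\mathcal W$. Then $G$ retracts onto $S$, so $S$ is a summand of every subgroup of $G$ that contains it.

**Lemma 2.6.** *Let $h\colon G\to\mathcal W$ be a homomorphism.*

(a) *If $2S=0$ and $h$ is injective on $S$, then $h$ splits $S$.*

(b) *Let $X_0,X_1,\dots$ and $Y_1,Y_2,\dots$ be triples on one form $(H,\lambda)\cong(H,-\lambda)$, with $H$ simple. Assume that the $X_i$ are pairwise nonisomorphic with $2w(X_i)=0$, and that $Y_1,-Y_1,Y_2,-Y_2,\dots$ are pairwise nonisomorphic. For $i\ge1$, let $g_i,g_i'\in G$ satisfy*
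$$2g_i=0,\qquad h(g_i)=w(X_i)+w(X_0),\qquad h(g_i')=w(Y_i)+w(X_0).$$
*Then the $g_i$ and $g_i'$ generate a subgroup $\mathbb Z_2^\infty\oplus\mathbb Z^\infty$ that is split by $h$.*

*Proof.* The torsion subgroup of $\mathcal W$ is a summand and a $\mathbb Z_2$-vector space, which gives (a).

In (b), a triple on $(H,\lambda)$ with $f\neq0$ is reduced, aperiodic and indecomposable. At most one $X_i$ has $f=0$. No $Y_i$ does, since $Y_i\not\cong-Y_i$. So the $w(X_i)$ are distinct basis elements of the torsion subgroup, except that one may be zero. It follows that the $h(g_i)$ are independent over $\mathbb Z_2$. Modulo torsion, the $h(g_i')$ form part of a basis. ∎

## 3 Summands from 2-fold branched covers

The figure eight knot $K_0$ bounds a genus one surface with Seifert matrix $\left(\begin{smallmatrix}1&1\\0&-1\end{smallmatrix}\right)$. Let $\eta_1,\eta_2$ be meridians of the two bands. Let $K(A,B)$ be the result of tying knots $A$ and $B$ in the bands, that is, of infection along $\eta_1$ and $\eta_2$. Write $O$ for the unknot and $\bar A$ for the mirror image of $A$. The knot $K(A,\bar A)$ is negative amphicheiral [L1, Lemma 2.1].

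**Definition.** $P(A)=K(A,O)\,\#\,K_0$ and $Q(A)=K(A,\bar A)\,\#\,K_0$.

Thus $2Q(A)=0$ in $\mathcal C$. Both operators are infections on the ribbon knot $K_0\#K_0$ along curves of linking number zero, so they carry $\mathcal F_j$ into $\mathcal F_{j+1}$ [CHL1, Theorem 7.1]. Knots of Arf invariant zero, such as the $(2,7)$-torus knot, lie in $\mathcal F_0$. Let $T_i$ be the connected sum of $i$ copies of that torus knot. The $Q(T_i)$ are the knots of [L1].

**Theorem 3.1.** *The knots $Q(T_i)$ and $P(T_i)$, $i\ge1$, generate a subgroup $\mathbb Z_2^\infty\oplus\mathbb Z^\infty$ of $\mathcal F_1$. It is split by a homomorphism $\mathcal C\to\mathcal W$ that vanishes on $\mathcal F_{1.5}$.*

*Proof.* Let $\Sigma_K$ be the 2-fold branched cover of a knot $K$. Let $H$ be the 5-primary part of $H_1(\Sigma_K)$, with linking form $\lambda$, and put $\chi_x=\lambda(x,\cdot)$. Using Casson–Gordon signatures, set
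$$f(x)=\sigma_1\tau(K,\chi_x)-\sigma_1\tau(K,\chi_0).$$
This defines a triple $X(K)$ in family (A). It is additive under connected sum [Gi, Li]. It is metabolic if $K$ is slice [CG], and more generally if $K\in\mathcal F_{1.5}$ [COT1, Theorem 9.11]. By Theorem 2.5, $K\mapsto w(X(K))$ is a homomorphism vanishing on $\mathcal F_{1.5}$.

The knots $K(A,B)$ all have the same form on $\mathbb Z_5$. Its isometries are $\pm1$ and its anti-isometries are $\pm2$. The functions $f$ are even. So such a triple is classified by the pair $(u,v)$ of its values on the characters labeled $1$ and $2$ in [L1], and its negative has pair $(-v,-u)$. Since $K_0$ has order 2, its pair is $(c,-c)$ for some $c$.

By Litherland's formula [Li], applied as in [L1, Lemma 2.3], the infections add $2\sigma_{a/5}(A)+2\sigma_{3a/5}(B)$ to the value on the character labeled $a$. Here $\sigma$ is the Tristram–Levine signature. With the conventions of [L1], $\sigma_{1/5}(T_i)=2i$ and $\sigma_{2/5}(T_i)=6i$. Hence
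$$X_i=X(K(T_i,\bar T_i))\ \text{ has pair }(c-8i,\,-c+8i),$$
$$Y_i=X(K(T_i,O))\ \text{ has pair }(c+4i,\,-c+12i).$$
The $X_i$, $i\ge0$, are distinct. The sum $u+v$ equals $\pm16i$ for $\pm Y_i$, so these are distinct as well. Now apply Lemma 2.6(b). ∎

For the next theorem we work in the smooth category, and use the following result of [HKL, Section 3]. There are topologically slice, negative amphicheiral knots $L_1,L_2,\dots$, with pairwise coprime determinants, such that the correction terms $d(\Sigma_{L_i},\mathfrak s_0+x)$ do not vanish identically on any metabolizer of $H_1(\Sigma_{L_i})$. Here $\mathfrak s_0$ is the spin structure and $x$ acts by Poincaré duality. These are the knots denoted $K_{D_{k_n},n}\#K_{U,n}$ in [HKL].

**Theorem 3.2.** *The $L_i$ generate a direct summand $\mathbb Z_2^\infty$ of the smooth concordance group, and hence of $\mathcal T$.*

*Proof.* Give $H_1(\Sigma_K)$ its linking form and the function
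$$f(x)=d(\Sigma_K,\mathfrak s_0+x)-d(\Sigma_K,\mathfrak s_0).$$
This triple lies in family (A), is additive under connected sum, and is metabolic when $K$ is smoothly slice [OS]. So $w$ gives a homomorphism $h\colon\mathcal C\to\mathcal W$.

Suppose that $h$ vanishes on a nonempty sum $L$ of distinct $L_i$. The linking form of $L$ has a metabolizer, because $L$ is topologically slice. By Theorem 2.5(c), $f$ vanishes on some metabolizer. The determinants are coprime, so this metabolizer is a direct sum of metabolizers for the individual $L_i$. Also $d(\Sigma_{L_i},\mathfrak s_0)=0$, since $2L_i$ is slice. This contradicts the result just quoted. So $h$ is injective on the subgroup generated by the $L_i$, and Lemma 2.6(a) applies. ∎

## 4 Summands deep in the solvable filtration

Fix $n\ge2$. A knot lies in a given term of the filtration smoothly if and only if it does so topologically (see [CHL2, Section 1]), so we use smooth manifolds. Write $M_K$ for zero surgery on $K$.

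A poly-(torsion-free abelian), or PTFA, group $G$ has a skew field of fractions $\mathcal K_G$. If $G'\to G$ is a homomorphism of PTFA groups and $C$ is a finitely generated free chain complex over $\mathbb ZG'$, then
$$\dim H_j(C;\mathcal K_{G'})\le\dim H_j(C;\mathcal K_G).\tag{1}$$
Indeed, by Strebel's theorem [S] applied to the kernel, a matrix over $\mathbb ZG'$ is injective if its image over $\mathbb ZG$ is. So ranks of matrices can only drop on passing to $G$.

We write $\rho$ for the von Neumann $\rho$-invariant, which is the $L^2$-signature defect of a bounding 4-manifold. For each closed 3-manifold $M$, the number $|\rho(M,\varphi)|$ is bounded independently of $\varphi$ [ChG]. Let $\rho_0(T)$ be the invariant of $M_T$ with its abelianization. It is the integral of the signature function of $T$ [COT2].

Let $\mathbb D=\mathbb Q(t)/\Lambda$, and let
$$\Gamma=\mathbb D\rtimes(\langle t\rangle\times\langle s\rangle),$$
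where $s$ acts as multiplication by 2. This group is metabelian and PTFA. The generator $s$ is included so that our triples will lie in family (B). A *$\Gamma$-manifold* is a closed oriented 3-manifold $M$ with a homotopy class of maps to $B\Gamma$ for which $H_*(M;\mathcal K_\Gamma)=0$.

**Definition.** Let $W$ be a compact connected oriented 4-manifold with a homomorphism $\psi\colon\pi=\pi_1(W)\to\Gamma$, whose boundary is a $\Gamma$-manifold. Call $W$ *null* if the following hold for some $r$.

- $W$ has signature zero.
- $H_j(W;\mathcal K_\Gamma)$ is zero for $j\ne2$ and has dimension $2r$ for $j=2$.
- There are classes $\ell_1,\dots,\ell_r\in H_2(W;\mathbb Z[\pi/\pi^{(n+1)}])$ and $e_1,\dots,e_r\in H_2(W;\mathbb Z[\pi/\pi^{(n)}])$ with $\ell_i\cdot\ell_j=0$ over the first ring and $\ell_i\cdot e_j=\delta_{ij}$ over the second.

Disjoint unions of null manifolds are also called null.

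Products $M\times I$ are null. Gluing along boundary components preserves nullity, by Novikov additivity, the Mayer–Vietoris sequence and naturality of the derived series. So $\Gamma$-manifolds, modulo boundaries of null manifolds, form an abelian group $U$ under disjoint union. A class is zero in $U$ exactly when it bounds a null manifold.

**Lemma 4.1.** *Let $W$ be connected and null, and let $\psi$ factor through $\psi'\colon\pi\to G$ with $G$ PTFA.*

(a) *If $G^{(n+1)}=1$, then $\rho(\partial W,\psi')=0$.*

(b) *Suppose $G^{(n)}=1$, and let $R$ be a ring with involution with $\mathbb QG\subset R\subset\mathcal K_G$. Let $E\subset\partial W$ be a knot exterior whose group has infinite cyclic image in $G$, with the meridian mapping to $a$. Let $\eta\subset E$ be a null-homologous curve that is annihilated by $\Delta(t)$ in the rational Alexander module and has Blanchfield self-pairing $\beta(t)/\Delta(t)$. If $\eta=0$ in $H_1(W;R)$, then $\beta(a)\in\Delta(a)R$.*

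*Proof.* By (1) and the Euler characteristic, $\partial W$ is acyclic over $\mathcal K_G$, and $H_*(W;\mathcal K_G)$ is concentrated in degree 2, where it has dimension $2r$.

For (a), the $\ell_i$ are independent over $\mathcal K_\Gamma$ because they have duals. Adjoin $r$ generators in degree 3 to the chain complex of $W$, with boundaries representing the $\ell_i$. The new complex has $H_3=0$ over $\mathcal K_\Gamma$, and hence over $\mathcal K_G$ by (1). So the $\ell_i$ span a half-dimensional isotropic subspace of the nonsingular intersection form over $\mathcal K_G$. Both the $L^2$-signature and the ordinary signature of $W$ therefore vanish.

For (b), the Gram matrix of the $\ell_i$ and $e_i$ is invertible over $R$, so these classes form a basis of $H_2(W;\mathcal K_G)$. Let $\eta'$ be a parallel copy of $\eta$. Choose a chain $c$ in $E$ with $\partial c=\Delta(a)\eta$. Then $c\cdot\eta'\equiv\pm\beta(a)$ modulo $\Delta(a)R$.

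Suppose that $\eta=\partial b$ and $\eta'=\partial b'$ for $R$-chains $b,b'$ in $W$. After adding a combination of the $\ell_i$ and $e_i$ to $b$, we may assume that $b$ has zero intersection with all of them. The cycle $z=c-\Delta(a)b$ is then orthogonal to the basis, so it vanishes in $H_2(W;\mathcal K_G)$. Hence
$$0=z\cdot b'=\pm\, c\cdot\eta'-\Delta(a)(b\cdot b'),$$
which proves (b). ∎

Let $(V_K,\lambda)$ be the rational Alexander module and Blanchfield form of $K$, with $\lambda$ linear in the first variable. Each $x\in V_K$ determines, up to conjugacy, a homomorphism
$$\varphi_x\colon\pi_1(M_K)\to V_K\rtimes\langle t\rangle\to\Gamma,\qquad(v,t^k)\mapsto(\lambda(v,x),t^k).$$
By (1), $(M_K,\varphi_x)$ is a $\Gamma$-manifold. Put
$$f(x)=[M_K,\varphi_x]-[M_K,\varphi_0]\in U .$$
Conjugation by $s$ takes $\varphi_x$ to $\varphi_{2x}$. So $X(K)=(V_K,\lambda,f)$ lies in family (B).

For $0\neq a\in\mathbb D$, write $[J,a]\in U$ for the class of $M_J$ with the abelian homomorphism sending the meridian to $a$. Then $[\bar J,a]=-[J,\pm a]$.

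**Lemma 4.2.** *The map $K\mapsto w(X(K))$ is a homomorphism $\mathcal C\to\mathcal W$ that vanishes on $\mathcal F_{n.5}$. Identify the Blanchfield form of $K(A,B)$ with that of $K_0$, and set $a_i(x)=\lambda(\eta_i,x)$. Then for $x\neq0$,*
$$[M_{K(A,B)},\varphi_x]=[M_{K_0},\varphi_x]+[A,\pm a_1(x)]+[B,\pm a_2(x)].\tag{2}$$
*If only one band is knotted, the term for the other is omitted.*

*Proof.* Let $K'$ be obtained from $K$ by infection along $\eta$ using $J$. The standard cobordism from $M_K\sqcup M_J$ to $M_{K'}$ is formed by gluing $M_K\times I$ to $M_J\times I$ along a solid torus, identifying $\eta$ with the meridian of $J$ [CHL1, Section 2]. Its second homology is carried by its boundary, so it has signature zero.

Suppose that $M_K$ and $M_J$ are $\Gamma$-manifolds whose homomorphisms send $\eta$ and the meridian of $J$ to the same nontrivial element. Then the homomorphisms extend over the cobordism. The solid torus is acyclic, so the cobordism is null with $r=0$.

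Taking $\eta$ to be a meridian of $K$ gives $X(K\#J)\cong X(K)\oplus X(J)$. Taking $\eta=\eta_1$ and then $\eta=\eta_2$ gives (2). Here $a_i(x)\ne0$, because $V_{K_0}$ is simple and each $\eta_i$ generates it; see the computation below.

Finally, let $W$ be an $(n.5)$-solution for $K$. The kernel $L$ of $V_K\to H_1(W;\Lambda)$ is a metabolizer [COT1, Theorem 4.4]. For $x\in L$, the map $\lambda(\cdot,x)$ vanishes on $L$. It extends over $H_1(W;\Lambda)$ because $\mathbb D$ is an injective $\Lambda$-module. So $\varphi_x$ extends over $W$.

The homology of $W$ over $\mathbb Q(t)$ is concentrated in degree 2, and $\chi(W)=b_2(W)$. By (1) and the definition of an $(n.5)$-solution, $W$ is null. Thus $f$ vanishes on $L$, and Theorem 2.5 completes the proof. ∎

From now on let $\Delta=t^2-3t+1$. The module $V_{K_0}$ is one dimensional over the field $\Lambda/(\Delta)\cong\mathbb Q(\sqrt5)$. It is generated by $\eta_1$ and $\eta_2$, and the Seifert matrix gives $\eta_2=u\eta_1$ with $u=\pm t^k(t-1)^{\pm1}$.

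For nonzero $a,a'\in\mathbb D$, write $a\sim a'$ if $a'\in\mathbb Q^\times t^{\mathbb Z}a$. The element $t-1$ has norm $-1$, whereas all elements of $\mathbb Q^\times t^{\mathbb Z}$ have positive norm. Hence
$$a_1(x)\not\sim a_2(x)\qquad(x\ne0).\tag{3}$$
The $a_1(x)$ fall into infinitely many equivalence classes, since infinitely many primes split in $\mathbb Q(\sqrt5)$.

**Lemma 4.3.** *Let $\mathcal L$ be a finite set of closed 3-manifolds containing $M_{P^{n-1}(O)}$, and let $C$ bound the absolute values of all their $\rho$-invariants. Let $J=P^{n-1}(T)$, where $\rho_0(T)>12C$. Consider a sum of at most twelve terms in $U$, each of the form $\pm[J,a']$ or $\pm[M,\varphi]$ with $M\in\mathcal L$. Suppose it has a term $+[J,a]$ and no term $-[J,a']$ with $a'\sim a$. Then the sum is nonzero.*

*Proof.* Suppose the terms bound a null manifold. Let $(W,\psi)$ be the component containing the term $[J,a]$, and put $\pi=\pi_1(W)$. Call a term $\pm[J,a']$ *foreign* if $a'\not\sim a$.

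*The tower.* Let $S\subset\mathbb Q\mathbb D$ be the multiplicative set generated by the elements $\Delta(a')$ and their conjugates in $\Gamma$, as $a'$ runs over the foreign terms. It lies in a commutative subring and is invariant under conjugation, so it is an Ore set in $\mathbb Q\Gamma$. Put
$$\Gamma_1=\Gamma,\qquad N_1=\ker\psi,\qquad R_1=\mathbb Q\Gamma S^{-1},$$
and define inductively
$$N_{i+1}=\ker\bigl(N_i\to H_1(W;R_i)\bigr),\qquad\Gamma_{i+1}=\pi/N_{i+1},\qquad R_{i+1}=\mathbb Q\Gamma_{i+1}.$$
Each $N_i$ is normal in $\pi$, and $N_i/N_{i+1}$ is torsion-free abelian. So $\Gamma_i$ is PTFA and $\Gamma_i^{(i+1)}=1$.

A boundary component $\pm M_J$ contains nested exteriors $E_1\supset\dots\supset E_n$ of the knots $P^{n-1}(T),\dots,P(T),T$. Let $\mu_i$ be their meridians, and let $G_i\subset\pi$ be the images of their groups. For $i<n$, the curve $\mu_{i+1}$ is parallel to $\eta_1$ in $E_i$. Therefore $G_{i+1}\subset[G_i,G_i]$. Since $[G_1,G_1]\subset N_1$, induction gives $[G_i,G_i]\subset N_i$. So the image of $G_i$ in $\Gamma_i$ is cyclic, generated by $\mu_i$.

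*For a foreign term, $\mu_n\in N_n$.* The polynomial $\Delta$ annihilates $V_J$. So the classes of elements of $[G_1,G_1]$ in $H_1(W;\mathbb Q\Gamma)$ are annihilated by an element of $S$. Hence $G_2\subset N_2$, and inductively $G_i\subset N_i$ for all $i\ge2$.

*For the term $[J,a]$, we have $\mu_i\notin N_i$ for $1\le i\le n$.* This holds for $i=1$. Assume it for some $i<n$, and let $g\in\Gamma_i$ be the image of $\mu_i$. In $E_i$, the curve $\mu_{i+1}$ has Blanchfield self-pairing $\beta/\Delta$ with $\beta$ prime to $\Delta$. Since $\Gamma_i^{(n)}=1$, Lemma 4.1(b) reduces the claim to showing that $\beta(g)\notin\Delta(g)R_i$.

For $i\ge2$ this holds because $\mathbb Q\Gamma_i$ is free over $\mathbb Q[g^{\pm1}]$. For $i=1$ we have $g=a$, and $R_1$ is free over $\mathbb Q\mathbb D\,S^{-1}$. A failure would give
$$\beta(a)\prod_j\Delta(a_j')\in\Delta(a)\,\mathbb Q\mathbb D$$
for finitely many $a'_j$, none a rational multiple of $a$. Choose a $\mathbb Q$-linear map $l\colon\mathbb D\to\mathbb R$ such that $e^{l(a)}$ is a root of $\Delta$ and no $e^{l(a'_j)}$ is. The ring homomorphism $\mathbb Q\mathbb D\to\mathbb R$ induced by $e^l$ kills $\Delta(a)$ but not the left side. This is a contradiction.

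*The signature count.* Compute $\rho$-invariants over $\Gamma_n$. On each boundary component $\pm M_J$, the group of $E_n$ has cyclic image. The infection formula ([COT2, Proposition 3.2], [CHL1, Lemma 2.3]) therefore gives
$$\rho(M_J)=\rho(M_{P^{n-1}(O)},\varphi')+\epsilon\,\rho_0(T)$$
for some $\varphi'$, where $\epsilon=0$ if $\mu_n\in N_n$ and $\epsilon=1$ otherwise.

Foreign terms have $\epsilon=0$. All other copies of $M_J$ appear with positive sign, and at least one has $\epsilon=1$. Thus $\rho(\partial W)\ge\rho_0(T)-12C>0$, contradicting Lemma 4.1(a). ∎

**Definition.** Choose knots $T^{(1)},T^{(2)},\dots$ of Arf invariant zero inductively, and put $J_k=P^{n-1}(T^{(k)})$. We require that $T^{(k)}$ satisfy the hypothesis of Lemma 4.3 for
$$\mathcal L=\{M_{K_0},\ M_{P^{n-1}(O)},\ M_{J_1},\dots,M_{J_{k-1}}\}.$$
Sufficiently large sums of $(2,7)$-torus knots of the appropriate handedness will do.

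**Theorem 4.4.** *The knots $Q(J_k)$ and $P(J_k)$, $k\ge1$, generate a subgroup $\mathbb Z_2^\infty\oplus\mathbb Z^\infty$ of $\mathcal F_n$. It is split by a homomorphism $\mathcal C\to\mathcal W$ that vanishes on $\mathcal F_{n.5}$.*

*Proof.* The knots lie in $\mathcal F_n$ because $J_k\in\mathcal F_{n-1}$. Put
$$X_0=X(K_0),\qquad X_k=X(K(J_k,\bar J_k)),\qquad Y_k=X(K(J_k,O)).$$
By Lemmas 2.6(b) and 4.2, it suffices to rule out isomorphisms
$$X_k\to X_l\ \ (0\le l<k),\qquad Y_k\to\pm Y_l\ \ (1\le l<k),\qquad Y_k\to-Y_k .$$

Let $\alpha$ be such an isomorphism. Let $f$ be the function of its source, and let $\pm f'$ be that of its target, where $f'$ belongs to $X_l$, $Y_l$ or $Y_k$. Fix $x\ne0$, and choose $y\ne0$ so that neither $a_1(y)$ nor $a_1(\alpha y)$ is equivalent to $a_1(x)$. Then
$$f(x)-f(y)\mp\bigl(f'(\alpha x)-f'(\alpha y)\bigr)=0 .$$
The terms involving $\varphi_0$ cancel. Formula (2) expands what remains into at most twelve terms of the kind allowed in Lemma 4.3, with $J=J_k$. One of them is $+[J_k,\pm a_1(x)]$.

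The only possible negative terms involving $J_k$ are
$$-[J_k,\pm a_2(x)],\qquad-[J_k,\pm a_1(y)],\qquad-[J_k,\pm a_1(\alpha y)].$$
By (3) and the choice of $y$, none of these has label equivalent to $a_1(x)$. This contradicts Lemma 4.3. ∎

**Corollary 4.5.** *In both categories and for every $n\ge1$, each of $\mathcal A$, $\mathcal F_n$ and $\mathcal F_n/\mathcal F_{n.5}$ has a direct summand isomorphic to $\mathbb Z^\infty\oplus\mathbb Z_2^\infty$.* ∎

## 5 Knots of algebraic order 4

We work in the topological category, which gives the stronger result. Suppose that $nK$ is slice for some $n\ge1$. Let $M=M_K$, and let $M_q$ and $M_\infty$ be its $q$-fold and infinite cyclic covers.

On $H=H^1(M_\infty;\mathbb Q)$ we have the deck transformation $t$ and Milnor's nonsingular skew form [M1]
$$\omega(x,y)=\langle x\cup y,[F]\rangle,$$
where $F$ is a lift of a capped Seifert surface. The Witt class of $(H,\omega,t)$ is the image of $\phi(K)$ in the rational algebraic concordance group, into which $\mathcal G$ injects [Le2].

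The 2-fold cover alone does not separate the irreducible factors of the Alexander polynomial. We will instead use a sequence of covers of growing degree.

Glue the exterior of a slice disk for $nK$ to the connected sum cobordisms of Lemma 4.2. The result is a 4-manifold $W$ with $\partial W=nM$ and $H_1(W)=\mathbb Z$, generated by any of the meridians. The pieces and their intersections are acyclic over $k(t)$ for every field $k$, so $W$ is as well. By Milnor duality, the image $L$ of $H^1(W_\infty;\mathbb Q)$ in $H^{\oplus n}$ is a metabolizer.

Choose an odd prime $p$ such that $t^{\pm1}$ preserve $\mathbb Z_{(p)}$-lattices in $H_1(M_\infty;\mathbb Q)$ and $H_1(W_\infty;\mathbb Q)$. The integral homology groups are finitely generated over $\mathbb Z[t^{\pm1}]$. It follows that
$$H_0=H^1(M_\infty;\mathbb Z_{(p)})\quad\text{and}\quad H_0'=H^1(W_\infty;\mathbb Z_{(p)})$$
are lattices in the corresponding rational cohomology groups. Choose $q_0\ge1$ with $t^{q_0}\equiv1 \bmod p$ on both.

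For $m\ge1$, put $d=p^{3m}$ and $q=q_0p^{3m}$. Then $t^q\equiv1\bmod d$ on both lattices. For $x\in p^{-m}H_0$, the character
$$p^{-2m}x\colon H_1(M_\infty)\to\mathbb Q/\mathbb Z_{(p)}=\mathbb Z[1/p]/\mathbb Z$$
has order dividing $d$ and is $t^q$-invariant. It extends to a character $\chi_x$ of $\pi_1(M_q)$ that vanishes on the $q$th power of a meridian. The choice of meridian is immaterial: $t-1$ is onto, so all elements of $H_1(M_\infty)\rtimes\langle t\rangle$ lying over $t$ are conjugate. The same construction applies to $W$, and it commutes with restriction to the boundary.

Fix a transcendental number $z$ on the unit circle, and let $\varepsilon\colon\pi_1(M_q)\to q\mathbb Z\cong\mathbb Z$ be the projection. Let $\varrho(M_q,\chi)$ be the signature defect of the representation $e^{2\pi i\chi}z^\varepsilon$ [APS, CG]. That is, if $r$ copies of $M_q$ bound a 4-manifold over $\mathbb Z_d\times\mathbb Z$, then $r\varrho$ is the twisted signature of that manifold minus its ordinary signature. Topological 4-manifolds may be used here, as is usual for Casson–Gordon invariants [FQ]. Set
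$$F_m(x)=\varrho(M_q,\chi_x)-\varrho(M_q,0)\qquad(x\in p^{-m}H_0),$$
and set $F_m=0$ elsewhere. The function $F_m$ is invariant under $p^{2m}H_0$. So the $F_m$ define a triple $X=(H,\omega,f)$ in family (C).

**Lemma 5.1.** *The sum of $n$ copies of $X$ is metabolic.*

*Proof.* Lift a bounded sequence in $L$, by a linear section, to a bounded sequence $(\hat x_m)$ in $H^1(W_\infty;\mathbb Q)$. For large $m$ we have $\hat x_m\in p^{-m}H_0'$. So the corresponding characters of the $n$ boundary components extend to a character $\chi$ of $\pi_1(W_q)$ with values in $\mathbb Z_d$.

We now argue as in [CG]. Let $\zeta$ be a primitive $d$th root of unity. Modulo $1-\zeta$, the twisted chain complex of $W_q$ over $\mathbb Z[\zeta][z^{\pm1}]$ becomes the chain complex of $W_\infty$ with $\mathbb F_p$ coefficients. The latter is acyclic over $\mathbb F_p(z)$. Ranks of matrices can only drop under reduction, so the twisted complex is acyclic over $\mathbb C$.

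The twisted signature of $W_q$ is therefore zero, both for $\chi$ and for the trivial character. Subtracting the two signature defects, we find that the values of $F_m$ on the $n$ components sum to zero. ∎

Let $\theta=\log(t^{q_0})$, acting on $H\otimes\mathbb Q_p$. It is the limit of $(t^q-1)/d$ as $m\to\infty$, and hence is a polynomial in $t$ over $\mathbb Q_p$. It is skew-adjoint, so the form $\omega(x,\theta y)$ is symmetric.

**Lemma 5.2.** *If $x\in H$ and $\omega(x,\theta x)\neq0$, then $f$ is nonzero on the constant sequence $x$.*

*Proof.* Modulo $\mathbb Z$, the invariant $\varrho$ is a homomorphism on the bordism group $\Omega_3(\mathbb Z_d\times\mathbb Z)\cong\mathbb Z_d$. This group is generated by the lens space $L(d,1)$, for which $\varrho\equiv\pm2/d$. It is also detected by
$$\operatorname{lk}(\chi)=\tfrac1d\langle\chi\cup\mathfrak b\chi,[M_q]\rangle\in\mathbb Q/\mathbb Z_{(p)},$$
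where $\chi$ is regarded as a class in $H^1(M_q;\mathbb Z_d)$ and $\mathfrak b$ is the Bockstein. Since $d$ is odd, $F_m(x)$ is not an integer whenever $\operatorname{lk}(\chi_x)\ne0$.

For large $m$, put $\xi=p^mx\in H_0$ and $\xi'=(t^q-1)\xi/d\in H_0$. The class $\chi_x$ pulls back to $\xi \bmod d$. Let $v$ be a $\mathbb Z_{(p)}$-cochain on $M_q$ lifting a cocycle for $\chi_x$. Its pullback has the form $u+d\cdot y$, where $u$ is a cocycle representing $\xi$. Then $\delta v/d$ pulls back to $\delta y$, while $(t^q-1)y$ represents $-\xi'$.

This says that $\mathfrak b\chi_x=-\partial\xi'$, where $\partial\colon H^j(M_\infty)\to H^{j+1}(M_q)$ is the connecting map of the Wang sequence. Up to sign, $\partial$ is linear over $H^*(M_q)$, and it carries evaluation on $[F]$ to evaluation on $[M_q]$. Hence
$$\operatorname{lk}(\chi_x)=\pm\frac{\omega(\xi,\xi')}{d}=\pm\,p^{-m}\,\omega\Bigl(x,\frac{t^q-1}{d}\,x\Bigr).$$
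The last factor converges $p$-adically to $\omega(x,\theta x)\ne0$. So $\operatorname{lk}(\chi_x)\neq0$, and thus $F_m(x)\neq0$, for all large $m$. ∎

**Theorem 5.3.** *If $K$ has finite order in the topological concordance group, then $K\#K$ is algebraically slice.*

*Proof.* Write $r(X)=N^\perp/N=Z\oplus X'$ as in Lemma 2.4. By Lemma 5.1 and Theorem 2.5, $X'\cong-X'$. So in the Witt group of the underlying forms,
$$[H]=[Z]+[X'],\qquad2[X']=0 .$$
Since $[H]$ has finite order, so does $[Z]$. It remains to prove that $2[Z]=0$.

The function $f$ vanishes on $Z$. By Lemma 5.2, $\omega(x,\theta x)=0$ for every $x\in N^\perp$ representing an element of $Z$. The operator $\theta$ descends to $Z\otimes\mathbb Q_p$, and by polarization the symmetric form $\omega(x,\theta y)$ vanishes there. As $\omega$ is nonsingular on $Z$, we get $\theta=0$ on $Z\otimes\mathbb Q_p$. Exponentiating gives $t^{q_0}=1$ on $Z$.

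The Alexander polynomial is odd at $\pm1$, so neither is an eigenvalue of $t$. Therefore $Z$ is an orthogonal sum of structures corresponding to hermitian forms over cyclotomic fields $\mathbb Q(\zeta_k)$ with $k\ge3$, and the Witt group splits accordingly [M2].

Each of these hermitian forms has finite order, so all of its signatures vanish and its rank is even. Its double has rank divisible by 4, square determinant and vanishing signatures. Hermitian forms over such a field are classified by rank, determinant modulo norms and signatures [La], so the double is hyperbolic. Thus $2[Z]=0$. ∎

**Corollary 5.4.** *In both categories, every knot of order 4 in $\mathcal G$ has infinite order in $\mathcal C$. In particular, Levine's homomorphism does not split.* ∎
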